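\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\s}{\sigma}
\newcommand{\Teim}{Teichm{\"u}ller }

\begin{document}

\title[Hyperbolic volume from quantum representations]{Hyperbolic volume from
the unitary quantum $SU(n)$ representations of the mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum $SU(n)$ representations of the mapping class group of
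a closed surface, taken at the unitary root of unity, compute hyperbolic volume
when the rank is large. Apply a mapping class to a typical coherent state, and
consider the largest probability of finding the result in a coherent state. As
the level and then the rank tend to infinity, this probability behaves as
$\exp(-n^2V/6\pi)$, where $V$ is the renormalized volume of the corresponding
quasi-Fuchsian manifold. For the powers of any pseudo-Anosov class, the decay
rate gives the volume of the mapping torus. Along the way we show that, in every
coprime degree, a random flat connection of large rank is close to the regular
representation of the surface group.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the geometry which the quantum $SU(n)$ representations see
in a mapping class. We first recall these representations. More detail is given
in section \ref{sec2}.

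Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ with a marked point
$p$, and let $\Gamma$ be the mapping class group of $(\Sigma,p)$. For coprime
integers $n\geq 2$ and $d$, let $M=M^{n,d}$ be the moduli space of flat
$SU(n)$-connections on $\Sigma-p$ whose holonomy around $p$ is $e^{2\pi i d/n}$.
It is a compact symplectic manifold of real dimension $2m$, where
$m=(n^2-1)(g-1)$. We write $dx$ for its Liouville measure, scaled to have mass
one. A point $\s$ of \Teim space $\T$ makes $M$ a K\"ahler manifold $M_\s$, and
geometric quantization gives a Hilbert space $\V_{k,\s}$ of holomorphic sections
for each $k$. The connection of Hitchin \cite{H} and of Axelrod, Della Pietra
and Witten \cite{ADW} yields a projective representation $\rho_k=\rho^{n,d}_k$
of $\Gamma$ on $\V_{k,\s}$.

Andersen \cite{A1} proved that these representations are asymptotically
faithful, and later that they determine the Nielsen--Thurston type \cite{A2}. It
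is natural to ask for a formula which extracts from them the main geometric
invariant of a pseudo-Anosov class, the hyperbolic volume of its mapping torus.
At the unitary root all matrix coefficients are bounded. The volume conjecture
of Chen and Yang \cite{CY} therefore uses a non-unitary Galois conjugate of the
theory. For closed manifolds it has been established for special families, such
as certain Dehn fillings of fundamental shadow links \cite{Sh,MWYY}. We will show
that the volume can be read off from the unitary representations themselves, for
every pseudo-Anosov class, if one lets the rank grow.

Fix $\s\in\T$. For $x\in M$ and large $k$, the \emph{coherent state} $s_x$ is a
unit vector in $\V_{k,\s}$ orthogonal to all sections which vanish at $x$. The
lines $[s_x]$ form a copy of $M$ in ${\mathbb P}(\V_{k,\s})$. For $f\in\Gamma$,
choose any linear lift $U$ of $\rho_k(f)$ and put
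\[
F_k(f,x)=\max_{y\in M}\frac{|\langle Us_x,s_y\rangle|^2}{\|Us_x\|^2}.
\]
This is the squared cosine of the Fubini--Study distance from $\rho_k(f)[s_x]$
to the copy of $M$.

For $\s,\s'\in\T$, let $V_R(\s,\s')$ be the renormalized volume of the
quasi-Fuchsian manifold with conformal boundary $(\s,\overline{\s'})$. We
normalize it as in \cite{BBB}, so that it vanishes for $\s=\s'$ and differs from
the volume of the convex core by a bounded amount. Throughout, $d=d(n)$ is any
choice of integers coprime to $n$.

\begin{theorem}\label{Main}
Let $f\in\Gamma$. For each $n$, the functions $F_k(f,\cdot)$ converge uniformly
as $k\to\infty$ to a positive function $F(f,\cdot)$ on $M^{n,d}$, and
\[
\lim_{n\to\infty}\int_{M^{n,d}}
\left|\frac1{n^2}\log F(f,x)+\frac{V_R(\s,f\s)}{6\pi}\right|dx=0 .
\]
\end{theorem}

In particular the limit
\[
E(f)=-\lim_{n\to\infty}\lim_{k\to\infty}\frac1{n^2}\int_{M^{n,d}}\log F_k(f,x)\,dx
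\]
exists and is equal to $V_R(\s,f\s)/6\pi$. In the two corollaries below, the
Nielsen--Thurston type and the mapping torus $\Sigma_f$ refer to the class which
$f$ defines on the closed surface.

\begin{corollary}\label{cor1}
If $f$ is pseudo-Anosov, then
\[
\lim_{j\to\infty}\frac{E(f^j)}{j}=\frac{\Vol(\Sigma_f)}{6\pi}.
\]
For arbitrary $f$, the sequence $E(f^j)$ grows linearly if $f$ has a
pseudo-Anosov piece, and is bounded otherwise.
\end{corollary}

The proof also gives information about the classical dynamics. Let $h_{n,d}(f)$
be the measure theoretic entropy of the action of $f$ on $(M^{n,d},dx)$.

\begin{corollary}\label{cor2}
If $f$ is pseudo-Anosov, then
\[
\limsup_{n\to\infty}\frac{h_{n,d}(f)}{n^2}\leq \frac{\Vol(\Sigma_f)}{6\pi}.
\]
\end{corollary}

The main new ingredient is the following theorem on holonomies. For
$\gamma\in\pi_1(\Sigma)$, the holonomy $x(\gamma)$ is defined up to conjugation
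and multiplication by a root of unity, so $|\tr x(\gamma)|$ is a function on $M$.

\begin{theorem}\label{Hol}
For every non-trivial $\gamma\in\pi_1(\Sigma)$,
\[
\lim_{n\to\infty}\frac1{n^2}\int_{M^{n,d}}|\tr x(\gamma)|^2\,dx=0 .
\]
\end{theorem}

The proof of Theorem \ref{Main} runs as follows. Toeplitz operators are
asymptotically equivariant under $\Gamma$, which is the key point of \cite{A1}.
Coherent states are not, because parallel transport squeezes them. By the work
of Charles \cite{Ch}, the squeezing is measured by a determinant which compares
two Hodge decompositions of the tangent space of $M$. Theorem \ref{Hol} lets us
replace the flat bundle by the regular representation, so that the determinant
can be computed on the universal cover of $\Sigma$. There its logarithmic
derivative is the trace of an integral operator, whose kernel restricts on the
diagonal to a Schwarzian derivative. By the formula of Krasnov and Schlenker
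\cite{KS}, this is the derivative of the renormalized volume.

Several of these steps have predecessors. For $d=0$, Magee \cite{M1,M2} has
determined the large $n$ behaviour of the expected trace of a holonomy, with much
finer information than Theorem \ref{Hol} provides. Dahlqvist and Lemoine
\cite{DL} have studied the same question for Yang--Mills measures. We need the
twisted moduli spaces, since these are the smooth ones, and we give a short
independent proof. It uses Goldman's twist flows \cite{G} to derive an identity
in the spirit of the Makeenko--Migdal equations. The passage to the universal
cover is a variant of L\"uck's approximation argument \cite{L}. The kernel which
appears there is that of Bergman and Schiffer \cite{BS}. Its relation to the
Liouville action was found by Takhtajan and Teo \cite{TT} in the setting of
universal \Teim space, and related determinants for quasi-Fuchsian groups appear
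in \cite{MT}. The constant $1/6\pi$ is the one in the formula of L\"uck and
Schick \cite{LS} for the $L^2$-torsion of a hyperbolic $3$-manifold.

Let us be clear about what is not proved. Our limits are taken in the order $k$,
$n$, $j$, and we cannot exchange the last two. For this reason Corollary
\ref{cor2} is only an inequality. Theorem \ref{Main} concerns matrix coefficients
rather than traces or eigenvalues. It does not imply the Chen--Yang conjecture,
nor the conjecture of Andersen, Masbaum and Ueno \cite{AMU} that pseudo-Anosov
classes have infinite order at large level (see \cite{D} for recent progress on
the latter).

The paper is organized as follows. In section \ref{sec2} we compute the large
level limit of $F_k$. Theorem \ref{Hol} is proved in section \ref{sec3}. In
section \ref{sec4} we differentiate the Hodge theoretic determinant and pass to
the universal cover, and in section \ref{sec5} we evaluate the resulting trace.
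Section \ref{sec6} contains the proofs of Theorem \ref{Main} and its corollaries.

\section{Coherent states and the projectively flat connection}\label{sec2}

We use the conventions of \cite[Section 1]{Ch}. Let $\cL$ be the Chern--Simons
line bundle over $M$, and let $\delta_\s$ be the square root of the canonical
bundle of $M_\s$. We put
\[
\V_{k,\s}=H^0(M_\s,\cL^k\otimes\delta_\s),
\]
with the $L^2$ inner product. Since $\delta_\s\cong\cL^{-1}$, this is the space
which has level $k-1$ in \cite{A1}, and it is shown in \cite{Ch} that the two
projective connections agree. The transformation $\rho_k(f)$ is the natural map
$\V_{k,\s}\to\V_{k,f\s}$ followed by parallel transport back to $\s$.

For $x\in M$, let $W_x$ be the adjoint representation of $\pi_1(\Sigma)$ on
$sl(n,\bC)$ defined by $x$. It is unitary of dimension $n^2-1$, and
\begin{equation}\label{adchar}
\tr W_x(\gamma)=|\tr x(\gamma)|^2-1 .
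\end{equation}
We have $T_xM\otimes\bC=H^1(\Sigma,W_x)$. The holomorphic tangent space $E_\s$ of
$M_\s$ at $x$ consists of the classes of anti-holomorphic $1$-forms, and its
Hermitian norm is a fixed multiple of their $L^2$ norm.

Let $P_\s$ be the projection onto $E_\s$ along $\overline{E}_\s$, and put
\[
D(\s,\s',x)=\bigl|\det\bigl(P_{\s'}:E_\s\to E_{\s'}\bigr)\bigr| .
\]
Two compatible complex structures on a symplectic vector space split
simultaneously into planes. Hence there are numbers $t_1,\dots,t_m\geq0$ such
that the identity map of $T_xM$, from the metric of $\s$ to that of $\s'$, has
singular values $e^{\pm t_i}$, and
\begin{equation}\label{cosh}
D(\s,\s',x)=D(\s',\s,x)=\prod_{i=1}^m\cosh t_i .
\end{equation}

We need the following part of the results of \cite[Section 2]{Ch}.

\begin{theorem}[Charles]\label{FIO}
For $f\in\Gamma$ there are linear lifts $U_k$ of $\rho_k(f)$ such that
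$U_kU_k^*=\mathrm{Id}+O(k^{-1})$ in operator norm, and whose Schwartz kernels
satisfy
\[
|U_k(y,x)|=\Bigl(\frac{k}{2\pi}\Bigr)^m
\Bigl(|\Phi(y,x)|^k\,|a(y,x)|+O(k^{-1})\Bigr)
\]
uniformly on $M\times M$. Here $\Phi$ and $a$ are smooth sections of Hermitian
line bundles, $|\Phi(fx,x)|=1$, and $|\Phi(y,x)|<1$ for $y\neq fx$. The number
$|a(fx,x)|^2$ is the modulus of the determinant of the projection of $E_\s$ onto
$E_{f\s}$ along $\overline{E}_\s$, at the point $fx$. For $f=1$ one can take
$U_k=\mathrm{Id}$.
\end{theorem}

\begin{proposition}\label{level}
Uniformly in $x\in M$,
\[
\lim_{k\to\infty}F_k(f,x)=D(\s,f\s,fx)^{-1}.
\]
\end{proposition}

\begin{proof}
Let $B_k(x)$ be the value at $(x,x)$ of the Schwartz kernel of the identity. The
case $f=1$ of Theorem \ref{FIO} gives $B_k=(k/2\pi)^m(1+O(k^{-1}))$. By the
reproducing property,
\[
|\langle U_ks_x,s_y\rangle|=\frac{|U_k(y,x)|}{\sqrt{B_k(x)B_k(y)}}
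=|\Phi(y,x)|^k|a(y,x)|+O(k^{-1}).
\]
Given $\varepsilon>0$, choose a neighbourhood of the graph of $f$ on which
$|a(y,x)|\leq|a(fx,x)|+\varepsilon$. Outside this neighbourhood $|\Phi|^k$ tends
to zero uniformly. So the maximum over $y$ tends to $|a(fx,x)|$, uniformly in
$x$. Moreover $\|U_ks_x\|=1+O(k^{-1})$. Finally, the projection in Theorem
\ref{FIO} is the inverse of $P_\s:E_{f\s}\to E_\s$, so
$|a(fx,x)|^2=D(\s,f\s,fx)^{-1}$ by (\ref{cosh}).
\end{proof}

\section{The holonomy of a random flat connection}\label{sec3}

In this section we prove Theorem \ref{Hol}. Write $\Lambda=\pi_1(\Sigma)$, with
standard generators $a_1,b_1,\dots,a_g,b_g$. Let $\Lambda_1$ be the free group on
$a_1,b_1$ and $\Lambda_2$ the free group on the remaining generators. Put
\[
c=[a_1,b_1]\in\Lambda_1,\qquad c'=[a_2,b_2]\cdots[a_g,b_g]\in\Lambda_2 .
\]
Then $\Lambda$ is the amalgamated product of $\Lambda_1$ and $\Lambda_2$ in which
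$c'=c^{-1}$. Neither $c$ nor $c'$ is a proper power, so the amalgamated subgroup
$\langle c\rangle$ is malnormal in each factor.

We regard $\alpha\in SU(n)^{2g}$ as a representation of the free group
$\Lambda_1*\Lambda_2$, and put $z=e^{2\pi id/n}$. Then $M$ is the quotient by
conjugation of the set $\{\alpha(cc')=z\}$, and $z$ is a regular value of
$\alpha\mapsto\alpha(cc')$. Let $\chi_\varepsilon\geq 0$ be the heat kernel of
$SU(n)$ at time $\varepsilon$. As $\varepsilon\to0$, the probability measures
proportional to
\begin{equation}\label{heat}
\chi_\varepsilon\bigl(z^{-1}\alpha(cc')\bigr)\,d\alpha ,
\end{equation}
where $d\alpha$ is Haar measure, converge weakly to a measure on this set. Its
image in $M$ is the normalized Liouville measure (see \cite{W} and \cite{AMW}).
We denote the expectation for the limit measure by $\bE$, and for a word $w$ in
the generators we put
\[
e_n(w)=\frac1n\,\bE\tr\alpha(w).
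\]
If two words are conjugate in $\Lambda$, then the traces of their images differ
by a fixed power of $z$. So $|e_n(w)|$ depends only on the conjugacy class of $w$
in $\Lambda$.

\begin{lemma}\label{sides}
If $w$ is a non-trivial element of $\Lambda_1$ or of $\Lambda_2$, then
$e_n(w)\to0$.
\end{lemma}

\begin{proof}
By the formula of Frobenius, a product of $h$ commutators of independent Haar
distributed matrices has the density
\[
p_h=\sum_\lambda(\dim\lambda)^{1-2h}\,\overline{\tr\lambda},
\]
where $\lambda$ runs over the irreducible representations of $SU(n)$. Thus
\[
\|p_h-1\|_{L^2}^2\leq\sum_{\lambda\neq1}(\dim\lambda)^{-2},
\]
and the right hand side tends to zero as $n\to\infty$ by \cite{GLM}.

Integrate (\ref{heat}) over the generators of $\Lambda_2$ and let
$\varepsilon\to0$. Since $p_1$ and $p_{g-1}$ are both in $L^2$, we find that the
law of $\alpha|_{\Lambda_1}$ has the density $p_{g-1}(z\alpha(c)^{-1})/Z$ with
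respect to Haar measure, where
\[
Z=\int p_1(u)\,p_{g-1}(zu^{-1})\,du\longrightarrow 1 .
\]
The $L^1$ distance of this density from $1$ is at most
$\|p_1\|_{L^2}\|p_{g-1}/Z-1\|_{L^2}$, which tends to zero. The same argument
applies to $\alpha|_{\Lambda_2}$.

For independent Haar distributed matrices in $U(n)$, the normalized trace of a
non-trivial word tends to zero in probability, by Voiculescu's theorem \cite{V}.
The modulus of this trace has the same law for $SU(n)$ as for $U(n)$. The lemma
follows.
\end{proof}

A word $w_1w_2\cdots w_l$ is \emph{cyclically reduced of length $l$} if $l\geq2$
is even and the $w_i$ lie alternately in $\Lambda_1-\langle c\rangle$ and
$\Lambda_2-\langle c'\rangle$. Such a word is non-trivial in $\Lambda$. Every
element of $\Lambda$ is conjugate either into one of the factors or to a
cyclically reduced word. For $1\leq a<b\leq l$ we write
\[
y_{ab}=w_{a+1}\cdots w_b,\qquad y'_{ab}=w_{b+1}\cdots w_l\,w_1\cdots w_a .
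\]

\begin{lemma}\label{SD}
Let $w=w_1\cdots w_l$ be cyclically reduced. For every integer $j$,
\[
l\,e_n(w)=-\sum_{a<b}(-1)^{a+b}
\Bigl(e_n\bigl(c^jy_{ab}c^{-j}y'_{ab}\bigr)+e_n\bigl(c^{-j}y_{ab}c^{j}y'_{ab}\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $C=\alpha(c)$, and let $H$ be one of the Hermitian matrices
\[
H_1=\frac{C^j+C^{-j}}{2},\qquad H_2=\frac{C^j-C^{-j}}{2i}.
\]
For real $s$, consider the map of $SU(n)^{2g}$ which fixes $\alpha|_{\Lambda_1}$
and conjugates $\alpha|_{\Lambda_2}$ by $e^{isH}$. It preserves Haar measure,
because $H$ depends only on $\alpha|_{\Lambda_1}$. It conjugates $\alpha(cc')$ by
$e^{isH}$, because $H$ commutes with $C$. So it preserves the measures
(\ref{heat}) and their limit.

The effect of this map on $\tr\alpha(w)$ is to insert $e^{\pm isH}$ after each
$w_a$, with alternating signs. The expectation is independent of $s$, and its
second derivative at $s=0$ gives
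\[
\bE\Bigl[\sum_a\tr\bigl(H^2\alpha(w_{a+1}\cdots w_lw_1\cdots w_a)\bigr)
+2\sum_{a<b}(-1)^{a+b}\tr\bigl(H\alpha(y_{ab})H\alpha(y'_{ab})\bigr)\Bigr]=0 .
\]
Now add the identities for $H_1$ and $H_2$. We have $H_1^2+H_2^2=1$, and for any
matrix $Y$,
\[
2(H_1YH_1+H_2YH_2)=C^jYC^{-j}+C^{-j}YC^j .
\]
This gives the stated formula.
\end{proof}

\begin{proposition}\label{first}
If $w$ is non-trivial in $\Lambda$, then $e_n(w)\to0$.
\end{proposition}

\begin{proof}
By Lemma \ref{sides} we may assume that $w$ is cyclically reduced of length $l$.
We argue by induction on $l$.

Fix $a<b$. One of the words $y_{ab}$, $y'_{ab}$ has at most $l/2$ syllables. Call
it $y=y_1\cdots y_t$, and call the other one $y'$. We claim that
\begin{equation}\label{comm}
e_n(y^{-1}c^{s}yc^{-s})\longrightarrow0\qquad\text{for every integer } s\neq0 .
\end{equation}
If $t=1$, this commutator represents a non-trivial element of one of the
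factors, by malnormality, and Lemma \ref{sides} applies. If $t\geq2$, it is
conjugate in $\Lambda$ to
\[
(y_1^{-1}c^sy_1)\,y_2\cdots y_{t-1}\,(y_tc^{-s}y_t^{-1})\,y_{t-1}^{-1}\cdots y_2^{-1}.
\]
Each bracket is a single syllable, and by malnormality it does not lie in
$\langle c\rangle$. So we have a cyclically reduced word of length
$2t-2\leq l-2$, and (\ref{comm}) follows from the induction hypothesis.

For $J\geq1$, consider the random matrices
\[
Y_\pm=\frac1J\sum_{j=1}^J\alpha(c^{\pm j}yc^{\mp j}).
\]
In the expansion of $\frac1n\bE\tr(Y_\pm^*Y_\pm)$, the $J$ diagonal terms
contribute $1/J$, and the other terms tend to zero by (\ref{comm}). Since
$\alpha(y')$ is unitary, the Cauchy--Schwarz inequality gives
\[
\limsup_{n\to\infty}\Bigl|\frac1n\,\bE\tr\bigl(Y_\pm\,\alpha(y')\bigr)\Bigr|\leq J^{-1/2}.
\]
Average the identity of Lemma \ref{SD} over $j=1,\dots,J$. By cyclicity of the
trace, the term indexed by $(a,b)$ becomes
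$\pm\frac1n\bE\tr((Y_++Y_-)\alpha(y'))$, whichever of the two words was the
shorter. Hence
\[
\limsup_{n\to\infty}|e_n(w)|\leq(l-1)J^{-1/2}.
\]
As $J$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hol}]
Let $w$ be a word representing $\gamma$. The conjugacy class of $\gamma$ in
$\Lambda$ is infinite. So for any $J$ there are conjugates $u_1,\dots,u_J$ of the
word $w$ which are distinct in $\Lambda$. Put $Y=\frac1J\sum_i\alpha(u_i)$. Then
$\tr Y=\tr\alpha(w)$, and therefore
\[
\frac1{n^2}\,\bE|\tr\alpha(w)|^2\leq\frac1n\,\bE\tr(Y^*Y)
=\frac1{J^2}\sum_{i,j}e_n(u_i^{-1}u_j).
\]
By Proposition \ref{first}, the right hand side tends to $1/J$.
\end{proof}

\section{Hodge theory with unitary coefficients}\label{sec4}

Let $W$ be a unitary representation of $\Lambda$ of finite dimension $N$. We
consider square integrable $1$-forms on $\Sigma$ with values in the associated
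flat bundle, and we write $\tau_W=\frac1N\Tr$ for the normalized trace of
operators on these forms. In parallel we consider the regular representation.
This means that we take square integrable $1$-forms on the universal cover
$\widetilde\Sigma$, together with the von Neumann trace $\tau$ of
$\Lambda$-equivariant operators \cite{At}. For an operator with a smooth kernel,
$\tau$ is the integral of the pointwise trace of the kernel over a fundamental
domain $\cF$. The next three paragraphs apply in both cases.

A complex structure $X$ on $\Sigma$ defines a norm $\|\cdot\|_X$ on $1$-forms.
For two complex structures $X$ and $Y$, the squared norms agree up to a factor
$K=K(X,Y)$ which does not depend on $W$. Let $Q_X$ and $\overline Q_X$ be the
orthogonal projections onto the holomorphic and the anti-holomorphic forms. Call
a form \emph{null} if it is an $L^2$ limit of differentials of compactly
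supported smooth sections. Both projections annihilate null forms, and a closed
form $\omega$ differs from $Q_X\omega+\overline Q_X\omega$ by a null form.

The Hermitian pairing
\[
(\omega,\eta)=i\int\langle\omega\wedge\overline\eta\rangle
\]
does not involve the complex structure. It vanishes if one form is closed and the
other is null. If $\eta$ has type $(1,0)$ for $X$, then
$(\omega,\eta)=\langle\omega,\eta\rangle_X$, and if $\eta$ has type $(0,1)$, then
$(\omega,\eta)=-\langle\omega,\eta\rangle_X$.

Let $T$ be the operator $Q_XQ_Y$ on the space of $X$-holomorphic forms. For such
forms $\varphi,\varphi'$ we get
\begin{gather*}
\langle T\varphi,\varphi'\rangle_X=(Q_Y\varphi,\varphi')
=\langle Q_Y\varphi,Q_Y\varphi'\rangle_Y,\\
\|\varphi\|_X^2=\|Q_Y\varphi\|_Y^2-\|\overline Q_Y\varphi\|_Y^2 .
\end{gather*}
So $T$ is self-adjoint and $1\leq T\leq K$. A smooth Beltrami differential $\mu$
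on $X$ acts on $1$-forms by sending a $(1,0)$-form $\varphi$ to the $(0,1)$-form
$\mu\varphi$, and by annihilating the $(0,1)$-forms. We define
\begin{equation}\label{defR}
R=R(X,Y,\mu)=T^{-1}Q_XQ_Y\overline Q_X\,\mu\,Q_X .
\end{equation}

For finite dimensional $W$, put
\[
G_W(X,Y)=\tfrac12\log\det T .
\]This is the logarithm of the modulus of the determinant of the Hodge projection
$H^{1,0}_X(\Sigma,W)\to H^{1,0}_Y(\Sigma,W)$. There are at most $gN$ independent
holomorphic forms, so
\begin{equation}\label{bound}
0\leq\frac1N\,G_W(X,Y)\leq\frac g2\log K .
\end{equation}
The bundle $W_x$ has a real structure which exchanges the two Hodge types. Hence,
if $X$ and $Y$ represent $\s$ and $\s'$,
\begin{equation}\label{GD}
G_{W_x}(X,Y)=\log D(\s,\s',x).
\end{equation}

\begin{lemma}\label{var}
Let $W$ be finite dimensional, and let $X_s$ be a smooth path of complex
structures with $X_0=X$ and tangent vector $\mu$ at $s=0$. Then
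\[
\frac{d}{ds}\Big|_{s=0}G_W(X_s,Y)=\re\Tr R(X,Y,\mu).
\]
\end{lemma}

\begin{proof}
Choose smoothly varying bases $\varphi_i(s)$ of the $X_s$-holomorphic forms,
orthonormal at $s=0$. Then
\[
2\,G_W(X_s,Y)=\log\det\bigl((Q_Y\varphi_i,Q_Y\varphi_j)\bigr)
-\log\det\bigl((\varphi_i,\varphi_j)\bigr).
\]
The $(1,0)$-forms of $X_s$ are, to first order, the multiples of
$dz+s\mu\,d\bar z$. So the derivative $\dot\varphi_i$ at $s=0$ is a closed form
with $(0,1)$-part $\mu\varphi_i$. Modulo null forms it equals
$Q_X\dot\varphi_i+\nu_i$, where $\nu_i=\overline Q_X\mu\varphi_i$.

The terms $Q_X\dot\varphi_i$ amount to a change of basis, and they contribute
equally to the two determinants. The terms $\nu_i$ do not contribute to the
second determinant, since $(\nu_i,\varphi_j)=0$. The matrix in the first
determinant is the matrix of $T$, and
\[
(Q_Y\nu_i,Q_Y\varphi_j)=\langle Q_XQ_Y\nu_i,\varphi_j\rangle_X .
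\]
So the $\nu_i$ contribute $2\re\Tr R$.
\end{proof}

We call a sequence $W_j$ of unitary representations, of dimensions $N_j<\infty$,
\emph{regular} if $\tr W_j(\gamma)/N_j\to0$ for every non-trivial
$\gamma\in\Lambda$.

\begin{lemma}\label{approx}
If $W_j$ is regular, then $\tau_{W_j}(R)\to\tau(R)$.
\end{lemma}

\begin{proof}
The function $1/t$ is a uniform limit of polynomials on $[1,K]$. The factors in
(\ref{defR}) are bounded independently of $W$, and the normalized trace of $Q_X$
is at most $g$. It is therefore enough to prove the statement for a word in
$Q_X$, $\overline Q_X$, $Q_Y$ and $\mu$ which contains at least one projection.

Let $\Delta$ be the Hodge Laplacian on $1$-forms for the hyperbolic metric of $X$
or of $Y$, and let $\Pi$ be the projection onto its kernel. Each of the three
projections is such a $\Pi$ composed with a pointwise projection onto forms of
one type. Choose an even Schwartz function $\psi$ with $0\leq\psi\leq1$ and
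$\psi(0)=1$, whose Fourier transform has compact support. Put
$\Pi_t=\psi(t\sqrt\Delta)$.

By finite propagation speed, the kernel of $\Pi_t$ on $\widetilde\Sigma$ is
smooth and supported within a bounded distance of the diagonal. The kernel with
coefficients in $W$ is the sum of its $\Lambda$-translates, weighted by $W$. Let
$A_t$ be our word with every $\Pi$ replaced by $\Pi_t$. It follows that
\[
\tau_W(A_t)=\tau(A_t)+\sum_{\gamma\neq1}c_\gamma\,\frac{\tr W(\gamma)}{N},
\]
where the sum is finite and the $c_\gamma$ do not depend on $W$. Hence
$\tau_{W_j}(A_t)\to\tau(A_t)$. In the same way, $\tau_{W_j}(\Pi_t)\to\tau(\Pi_t)$.

It remains to bound the error made in replacing $\Pi$ by $\Pi_t$. The operator
$\Pi_t-\Pi$ is positive, so its trace norm equals its trace. The Euler
characteristic gives $\tau_W(\Pi)\geq2g-2$. On $\widetilde\Sigma$ we have
$\tau(\Pi)=2g-2$, which is the first $L^2$-Betti number of $\Sigma$. Therefore
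\[
\limsup_{j\to\infty}\tau_{W_j}(\Pi_t-\Pi)\leq\tau(\Pi_t-\Pi).
\]
The right hand side tends to zero as $t\to\infty$, by dominated convergence. We
replace the factors of the word one at a time, and the lemma follows.
\end{proof}

\section{The universal cover and the Schwarzian derivative}\label{sec5}

We now compute $\tau(R)$. By the theorem of Bers, $\Lambda$ acts as a
quasi-Fuchsian group whose domains of discontinuity $\Omega_+$ and $\Omega_-$
have the quotients $X$ and $\overline Y$. We arrange that $\infty\in\Omega_-$.
Both domains are identified with $\widetilde\Sigma$. This gives an equivariant,
orientation reversing, quasiconformal diffeomorphism $r:\Omega_+\to\Omega_-$,
which extends continuously by the identity on the limit set. Under $r$, the
holomorphic forms on $\Omega_-$ correspond to the $Y$-anti-holomorphic forms.

Let $\kappa:\bD\to\Omega_+$ be a Riemann map. Its Schwarzian derivative $S\kappa$
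descends to a holomorphic quadratic differential on $X$. We write $dA$ for
Euclidean area.

\begin{proposition}\label{trace}
We have
\[
\tau\bigl(R(X,Y,\mu)\bigr)=\frac1{6\pi}\int_XS\kappa\cdot\mu\;dA .
\]
\end{proposition}

\begin{proof}
We first show that if $\eta$ is a closed square integrable $1$-form on the plane,
then $\eta|_{\Omega_+}-r^*\eta$ is null. Such an $\eta$ is a limit of forms $du$
with $u\in C_c^\infty(\bC)$, and $r^*$ is bounded on $L^2$ forms. So we may assume
that $\eta=du$ with $u$ real. The function $v=u-u\circ r$ on $\Omega_+$ has finite
energy, and it tends to zero at the boundary. Its truncations
$\operatorname{sign}(v)\max(|v|-\varepsilon,0)$ have compact support and converge
to $v$ in energy. Hence $dv$ is null.

Let $\nu\,d\bar z$ be an anti-holomorphic square integrable form on $\Omega_+$,
extended by zero to the plane. Consider the Beurling transform
\[
B\nu(z)=-\frac1\pi\,\mathrm{p.v.}\!\int\frac{\nu(w)}{(z-w)^2}\,dA(w).
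\]
The form $\eta=\nu\,d\bar z+B\nu\,dz$ is closed and square integrable on the
plane. On $\Omega_-$ it has type $(1,0)$, so it is holomorphic there and
$Q_Yr^*\eta=0$. By the previous paragraph, $Q_Y(\eta|_{\Omega_+})=0$. On
$\Omega_+$ the form $B\nu\,dz$ is closed, hence holomorphic. We conclude that
\[
T^{-1}Q_XQ_Y(\nu\,d\bar z)=-B\nu\,dz|_{\Omega_+}.
\]

Next we pull this operator back to $\bD$ by $\kappa$. Its kernel becomes
$\kappa'(z)\kappa'(w)/\pi(\kappa(z)-\kappa(w))^2$. For anti-holomorphic $\nu$ and
$z\in\bD$, the principal value integral of $\nu(w)/(z-w)^2$ over $\bD$ vanishes,
as one checks on the monomials $\bar w^j$. So we may use instead the kernel
$L/\pi$, where
\[
L(z,w)=\frac{\kappa'(z)\kappa'(w)}{(\kappa(z)-\kappa(w))^2}-\frac1{(z-w)^2}.
\]
The function $L$ is symmetric and holomorphic on $\bD\times\bD$, and
$L(z,z)=S\kappa(z)/6$. Since $\Omega_+$ is bounded, $L(z,\cdot)$ is square
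integrable, locally uniformly in $z$. Since $\kappa$ conjugates one group of
M\"obius transformations to another, $L\,dz\,dw$ is $\Lambda$-invariant.

As $L(z,\cdot)$ is holomorphic, integrating it against a $(0,1)$-form gives the
same result as integrating it against the anti-holomorphic projection of that
form. Therefore, for holomorphic $\varphi$,
\[
(R\varphi)(z)=\frac1\pi\int_\bD L(z,w)\,\mu(w)\,\varphi(w)\,dA(w).
\]
Let $b(w,z)=\pi^{-1}(1-w\bar z)^{-2}$ be the Bergman kernel. We have $R=Q_XRQ_X$,
so the kernel of $R$ at $(z,z)$ is $(R\,b(\cdot,z))(z)$. Thus
\[
\tau(R)=\frac1\pi\int_{z\in\cF}\int_{w\in\bD}L(z,w)\,\mu(w)\,b(w,z)\,dA(w)\,dA(z).
\]
This integral converges absolutely, by the Cauchy--Schwarz inequality. The
integrand is a density which is invariant under the diagonal action of $\Lambda$,
so we may integrate over $z\in\bD$ and $w\in\cF$ instead. The reproducing
property in the variable $z$ now gives
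\[
\tau(R)=\frac1\pi\int_\cF L(w,w)\,\mu(w)\,dA(w),
\]
which is the claim.
\end{proof}

The same integral appears in the variation of the renormalized volume. We quote
this in the normalization of \cite[Section 3]{BBB}.

\begin{theorem}[Krasnov and Schlenker \cite{KS}]\label{KSthm}
The function $V_R$ is smooth and vanishes on the diagonal. Its derivative at
$(X,Y)$, in the direction of a Beltrami differential $\mu$ on $X$, is
$\re\int_XS\kappa\cdot\mu\,dA$.
\end{theorem}

\begin{theorem}\label{L2}
For every regular sequence $W_j$ and all complex structures $X$ and $Y$,
\[
\lim_{j\to\infty}\frac{G_{W_j}(X,Y)}{N_j}=\frac{V_R(X,Y)}{6\pi}.
\]
\end{theorem}

\begin{proof}
Let $X_s$, $0\leq s\leq1$, be a smooth path from $Y$ to $X$, with tangent vectors
$\mu_s$. Since $G_W(Y,Y)=0$, Lemma \ref{var} gives
\[
\frac{G_{W_j}(X,Y)}{N_j}=\int_0^1\re\tau_{W_j}\bigl(R(X_s,Y,\mu_s)\bigr)\,ds .
\]
The integrand is bounded uniformly in $j$ and $s$. By Lemma \ref{approx},
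Proposition \ref{trace} and Theorem \ref{KSthm}, it converges for each $s$ to
$\frac1{6\pi}\frac{d}{ds}V_R(X_s,Y)$. The theorem follows by dominated
convergence.
\end{proof}

Since $G_W\geq0$, this also gives another proof that quasi-Fuchsian manifolds
have non-negative renormalized volume, which is a theorem of Bridgeman, Brock and
Bromberg \cite{BBB}.

\section{The volume formula}\label{sec6}

\begin{proof}[Proof of Theorem \ref{Main}]
By Proposition \ref{level}, the limit $F(f,x)=D(\s,f\s,fx)^{-1}$ exists uniformly
in $x$. Let $X$ and $Y$ represent $\s$ and $f\s$. The map $f$ preserves $dx$. So,
by (\ref{GD}), it is enough to show that
\begin{equation}\label{goal}
\int_{M^{n,d}}\left|\frac{G_{W_x}(X,Y)}{n^2-1}-\frac{V_R(X,Y)}{6\pi}\right|dx
\longrightarrow0 .
\end{equation}

Let $\varepsilon>0$. There are a finite set $\Lambda_0\subset\Lambda-\{1\}$ and a
number $\beta>0$ with the following property: if $|\tr W(\gamma)|<\beta N$ for all
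$\gamma\in\Lambda_0$, then $G_W(X,Y)/N$ is within $\varepsilon$ of
$V_R(X,Y)/6\pi$. For otherwise we could construct a regular sequence which
contradicts Theorem \ref{L2}. By Theorem \ref{Hol} and (\ref{adchar}), the measure
of the set of $x$ for which $W_x$ satisfies these finitely many inequalities
tends to one. On the complement of this set, the integrand is bounded
independently of $n$, by (\ref{bound}). This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We have $6\pi E(f^j)=V_R(\s,f^j\s)$. For pseudo-Anosov $f$, Brock and Bromberg
\cite{BB} and Kojima and McShane \cite{KM} have shown that $V_R(\s,f^j\s)/j$
converges to $\Vol(\Sigma_f)$.

In general, $V_R$ differs from the volume of the convex core by a bounded amount
\cite{S}. By Brock's theorem \cite{B}, the latter is comparable to the
Weil--Petersson distance, up to additive and multiplicative constants. The
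Weil--Petersson distance from $\s$ to $f^j\s$ grows linearly if $f$ has a
pseudo-Anosov piece, and it is bounded otherwise \cite{DW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The map $f$ is symplectic, so the sum of its positive Lyapunov exponents is the
sum of the $m$ largest ones. Ruelle's inequality \cite{R} and subadditivity give,
for every $j\geq1$,
\[
h_{n,d}(f)\leq\frac1j\int_M\log\bigl\|\wedge^m d_xf^j\bigr\|\,dx ,
\]
where the norm is taken in the metric of $M_\s$.

The map $f^j$ is an isometry from $M_\s$ to $M_{f^j\s}$. So the singular values of
$d_xf^j$ are the numbers $e^{\pm t_i}$ attached to the pair $(\s,f^j\s)$ at the
point $f^jx$. Since $e^t\leq2\cosh t$, formula (\ref{cosh}) shows that the
integrand is at most $\log D(\s,f^j\s,f^jx)+m\log2$. By (\ref{GD}) and
(\ref{goal}),
\[
\limsup_{n\to\infty}\frac{h_{n,d}(f)}{n^2}
\leq\frac1j\left(\frac{V_R(\s,f^j\s)}{6\pi}+(g-1)\log2\right).
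\]
As $j\to\infty$, the right hand side tends to $\Vol(\Sigma_f)/6\pi$.
\end{proof}

\end{document}
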